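\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{The Johnson--Lindenstrauss Lemma Fails in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $L_2$ is the only $L_p$ space in which every set of $n$ points
embeds with bounded distortion into a subspace of dimension $O(\log n)$.
This answers, for the $L_p$ spaces, a question asked by Johnson and
Lindenstrauss in 1984.

More precisely, let $1<p<\infty$ with $p\neq 2$, and let
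$p^*=\max\{p,\,p/(p-1)\}$. For every $D\ge1$ we construct $n$ points of $L_p$
that embed with distortion $D$ into a $d$-dimensional subspace of $L_p$ only if
\[
  d\ \ge\ c_{p,D}\left(\frac{\log n}{\log\log n}\right)^{p^*/2}.
\]
The embedding may be nonlinear, and the subspace may depend on the points.
For $1<p<2$ we also show that the dimension needed to embed $n$ points of $L_p$
into $\ell_1$ is polylogarithmic, with an exponent between $p^*/2-1$ and $p^*+1$.

The hard point sets come from rounding random subspaces to the integer lattice.
\end{abstract}

\section{Introduction}\label{sec:intro}
Dimension reduction replaces a set $X$ of $n$ points in $\ell_p$ by a set with
few coordinates and nearly the same distances. It is a form of sparsification:
$\|x-y\|_p^p$ is a sum with one term for each coordinate, and we want a shorter
sum. The problem has several versions, which differ in what the new terms may be.
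In the strictest, they must be reweighted terms of the original sum. For $p=2$,
the theorem of Batson, Spielman and Srivastava~\cite{BSS} shows that
$O(n/\epsilon^2)$ of these preserve all distances up to a factor $1+\epsilon$.
We study the most permissive version, due to Johnson and
Lindenstrauss~\cite{JL}, which allows any map into any low-dimensional subspace
of $L_p$. We say that $X$ \emph{embeds with distortion $D$} into a normed space
$Z$ if there is a map $F:X\to Z$ such that
\begin{equation}\label{eqn:distortion}
  \|x-y\|_p\ \le\ \|F(x)-F(y)\|_Z\ \le\ D\,\|x-y\|_p
  \qquad\text{for all }x,y\in X .
\end{equation}

For $p=2$ this freedom brings an exponential saving. The
Johnson--Lindenstrauss lemma embeds any $n$ points with distortion $1+\epsilon$
into dimension $O(\epsilon^{-2}\log n)$, and a volume argument shows that
dimension $\Omega(\log n)$ is needed for every fixed distortion. Johnson and
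Lindenstrauss asked what happens in other spaces. Their lemma is known to fail
for $p=1$ and $p=\infty$, where the dimension must be a power of
$n$~\cite{BC,Matousek}.

We show that it fails for all the remaining values of $p$. Throughout, $p'$ is
the conjugate exponent $p/(p-1)$, and $p^*=\max\{p,p'\}$. Note that $p^*>2$
unless $p=2$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ with $p\neq2$. There are constants $c_p,C_p>0$ such that for
every $D\ge1$ and $n\ge16$, some set of at most $n$ points in $\ell_p$ does not
embed with distortion $D$ into any subspace of $L_p$ of dimension less than
\[
  \frac{c_p}{D^{C_p}}\left(\frac{\log n}{\log\log n}\right)^{p^*/2}.
\]
\end{theorem}

The dependence on $D$ is polynomial, so an embedding into dimension $O(\log n)$
must have distortion at least a fixed power of $\log n$. For constant $D$, the
dimension in the theorem is within a constant factor of the number of
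coordinates that our points have to begin with. These sets can hardly be
compressed at all.

\subsection{Embeddings into $\ell_1$}
When $1<p<2$ the space $L_p$ is isometric to a subspace of $L_1$, so one may
also use $\ell_1^d$ as the target. Our lower bound extends to this setting, and
here we can also prove a polylogarithmic upper bound.

\begin{theorem}\label{thm:ellone}
Fix $1<p<2$ and $D>1$. Let $d(n)$ be the least $d$ such that every $n$-point
subset of $L_p$ embeds into $\ell_1^d$ with distortion $D$. Then for $n\ge 16$,
\[
  c_{p,D}\left(\frac{\log n}{(\log\log n)^2}\right)^{p'/2-1}
  \ \le\ d(n)\ \le\ C_{p,D}\,(\log n)^{p'+1}.
\]
\end{theorem}

Thus the exponent of $\log n$ has order $1/(p-1)$ as $p\to1$. We prove this in
Section~\ref{sec:ellone}. We do not obtain a polylogarithmic upper bound for
embeddings of $L_p$ into itself, and that problem remains open.

\subsection{Prior Work}\label{sec:prior}
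Ball~\cite{Ball} showed that $n$ points of $L_p$ embed isometrically into
$\ell_p^{d}$ with $d=\binom n2$. The sparsification theorem of~\cite{BSS} led to
sharper bounds for approximate embeddings. Newman and Rabinovich~\cite{NewmanR}
used it to get dimension $O(n/\epsilon^2)$ for $p=1$, and
Schechtman~\cite{Schechtman} used it to embed $m$-dimensional subspaces of $L_p$
into dimension $O(m^{p/2})$ for even $p$; see the survey~\cite{NaorBourbaki}.
A recent preprint of OpenAI~\cite{OpenAI} proves that dimension $n^{o(1)}$
suffices for all fixed $1<p<\infty$ and $D>1$.

The lower bound for $p=\infty$ is due to Matou\v{s}ek~\cite{Matousek}. Brinkman
and Charikar~\cite{BC} proved the bound $n^{\Omega(1/D^2)}$ for embeddings into
$\ell_1^d$, and Talagrand's theorem~\cite{Talagrand} transfers it to subspaces
of $L_1$. Charikar and Sahai~\cite{CS} and Lee, Mendel and Naor~\cite{LMN} ruled
out dimension reduction by \emph{linear} maps for $p\neq2$. Johnson and
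Naor~\cite{JN} showed that a space satisfying the linear form of the lemma is
very close to Euclidean. These results on linear maps do not constrain
nonlinear ones. Naor's survey~\cite{NaorICM} describes the nonlinear problem.

The closest earlier work is that of Naor and Ren~\cite{NaorRen}. They proved
that for $p>2$, embeddings into the particular space $\ell_p^d$ require
$d\ge(\log n)^{p/2-o(1)}$. Their examples come from snowflakes of Euclidean
space. Such sets are isometric to subsets of $L_2$, so they do embed into
$O(\log n)$-dimensional subspaces of $L_p$. To our knowledge, no
superlogarithmic lower bound was known for any $1<p<2$, even with target
$\ell_p^d$, and none was known for subspace targets for any $1<p<\infty$.

We use several known ideas. Smoothing an embedding of a discrete set and then
differentiating it is the method of Bourgain's discretization
theorem~\cite{Bourgain,GNS}. Point sets defined by random hyperplanes were
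studied by Plan and Vershynin~\cite{PV}. The threshold $m^{p/2}$ comes from the
theory of Euclidean sections of $\ell_p^N$~\cite{FLM}. Our counting argument for
$p>2$ is in the spirit of those in~\cite{Matousek,LarsenNelson}.

\section{Preliminaries}
All spaces are real. We write $|x|$ for the Euclidean norm and $\partial_v$ for
the derivative in direction $v$. The letters $c,C$ denote positive constants
that depend only on their subscripts and may change from line to line.

\subsection{Gaussian Inequalities}
Let $G,G'$ be independent standard Gaussian vectors in $\R^m$, let $g$ be one in
$\R^N$, and let $\gamma$ be a standard Gaussian variable with density $\varphi$.
We recall that $\E|G|\ge\sqrt m/2$. Also, $(\E|\gamma|^s)^{1/s}$ lies between
$1/2$ and $1$ for $1\le s\le2$, and is at most $\sqrt s$ for all $s\ge1$. It
follows that
\begin{equation}\label{eqn:width}
  \E\|g\|_s\le\sqrt s\,N^{1/s}
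  \qquad\text{and}\qquad
  \E\|g\|_s\le e\sqrt{\min\{s,\,2+\log N\}}\;N^{1/s},
\end{equation}
where the second bound also covers $s=\infty$. (For $s>t=2+\log N$, use
$\|g\|_s\le\|g\|_t$ and $N^{1/t}\le e$.)

\begin{lemma}[Chevet's Inequality]\label{lem:chevet}
Let $a_1,\dots,a_N$ be independent uniformly random unit vectors in $\R^m$, and
let $U$ be a subset of the Euclidean unit ball of $\R^N$. Then
\[
  \E\sup_{u\in U}\Big|\sum_i u_ia_i\Big|\ \le\ 1+\frac{2}{\sqrt m}\,
  \E\sup_{u\in U}\ip gu .
\]
\end{lemma}
\begin{proof}
For independent copies $G_i$ of $G$, Chevet's inequality in Gordon's
form~\cite{Gordon} states that
$\E\sup_{U}|\sum_iu_iG_i|\le\E|G|+\E\sup_U\ip gu$.
Take $a_i=G_i/|G_i|$. The lengths $|G_i|$ are independent of the $a_i$, so by
Jensen's inequality the left side is at least
$\E|G|\cdot\E\sup_U|\sum_iu_ia_i|$.
\end{proof}

For the same random vectors and any $\lambda$-Lipschitz function $\xi$ on the
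sphere, concentration of measure and Hoeffding's inequality give
(see~\cite[Chapters 2 and 5]{Vershynin})
\begin{equation}\label{eqn:concentration}
  \Pr\Big[\frac1N\sum_i\xi(a_i)\ge\E\,\xi(a_1)+t\Big]
  \ \le\ \exp(-cNmt^2/\lambda^2).
\end{equation}
We also need the inequality of Maurey and Pisier~\cite{Pisier}. If $h$ is a
smooth map with bounded derivative from $\R^m$ to a finite-dimensional normed
space, then
\begin{equation}\label{eqn:pisier}
  \E\|h(G)-h(G')\|\ \le\ \frac\pi2\,\E\|\partial_{G'}h(G)\| .
\end{equation}
To see this, differentiate $h(G\sin\theta+G'\cos\theta)$ for
$0\le\theta\le\pi/2$. At every $\theta$, the position and the velocity are
independent standard Gaussian vectors.

\subsection{Subspaces of $L_p$}
We use one fact about subspaces for each side of $p=2$.

\begin{lemma}\label{lem:square}
Let $1\le q\le2$, and let $z_1,\dots,z_N$ lie in a $d$-dimensional subspace of
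$L_q$. Then
\[
  \Big\|\Big(\sum_iz_i^2\Big)^{1/2}\Big\|_q
  \ \le\ 2\,d^{1/q-1/2}\Big(\sum_i\|z_i\|_q^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
By a theorem of Lewis~\cite{Lewis}, the subspace has a Euclidean norm
$\|\cdot\|_H$ with $\|z\|_q\le\|z\|_H\le d^{1/q-1/2}\|z\|_q$. So
\[
  \frac12\Big\|\Big(\sum_iz_i^2\Big)^{1/2}\Big\|_q
  \le\Big(\E\Big\|\sum_ig_iz_i\Big\|_q^q\Big)^{1/q}
  \le\Big(\E\Big\|\sum_ig_iz_i\Big\|_H^2\Big)^{1/2}
  =\Big(\sum_i\|z_i\|_H^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:few}
Let $2<p<\infty$ and $d\ge1$. There is a family of at most $\exp(C_pd^{p+2})$
normed spaces of dimension $d$ such that every subspace of $L_p$ of dimension at
most $d$ embeds linearly with distortion $4$ into one of them.
\end{lemma}
\begin{proof}
By enlarging the subspace we may assume that its dimension is $d$. Bourgain,
Lindenstrauss and Milman~\cite{BLM} proved that it embeds linearly with
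distortion $2$ into $\ell_p^M$ for some $M=M(p,d)\le C_pd^{p/2}\log(2d)$. Choose
an Auerbach basis of the image, that is, unit vectors $z_1,\dots,z_d$ with
$\max_i|t_i|\le\|\sum_it_iz_i\|_p$ for all scalars $t_i$. Round each entry of
each $z_i$ to the nearest multiple of $1/(3dM)$, obtaining $z_i'$. Then
\[
  \Big\|\sum_it_i(z_i-z_i')\Big\|_p\le\frac13\max_i|t_i|
  \le\frac13\Big\|\sum_it_iz_i\Big\|_p ,
\]
so the linear map $z_i\mapsto z_i'$ has distortion at most $2$. There are at
most $(6dM+1)^{dM}$ possible rounded bases.
\end{proof}

\subsection{Rounding and Smoothing}\label{sec:rounding}
Let $A$ be an $N\times m$ matrix whose rows $a_1,\dots,a_N$ are unit vectors,
and let $L$ be a positive integer. Put $\psi(t)=\max\{-1,\min\{1,t\}\}$, and
define $\sigma:\R^m\to\mathbb Z^N$ by
\[
  \sigma(x)_i=\big\lfloor L\,\psi(\ip{a_i}{x})\big\rfloor .
\]
Our point sets are built from the sets $X(A,L)=\sigma(\R^m)\subset\ell_p^N$.

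The $i$th coordinate of $\sigma$ increases by $1$ across each of the hyperplanes
\[
  H_{ik}=\{x:\ip{a_i}x=k/L\},\qquad -L<k\le L,
\]
and is constant between them. Since $M$ hyperplanes cut $\R^m$ into at most
$(M+1)^m$ open cells,
\begin{equation}\label{eqn:count}
  |X(A,L)|\le(2LN+1)^m .
\end{equation}
This bound includes the values taken on the hyperplanes. Indeed, if we pick one
point for each value of $\sigma$ and lower all the thresholds $k/L$ slightly,
then these points lie in distinct open cells.

Suppose that $F:X(A,L)\to Z$ satisfies \eqref{eqn:distortion}, where $Z$ has
finite dimension. For $r>0$ we define
\[
  f=F\circ\sigma\qquad\text{and}\qquad h(x)=\E f(x+rG).
\]
The map $h$ is smooth and has bounded derivative. As $\psi$ is $1$-Lipschitz and
rounding changes the difference of two numbers by at most $1$,
\begin{equation}\label{eqn:coarse}
  \|f(x)-f(y)\|\le D\big(L\|A(x-y)\|_p+N^{1/p}\big).
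\end{equation}
Each entry of $AG$ is a standard Gaussian variable, so
$\E\|AG\|_p\le\sqrt p\,N^{1/p}$. Hence, for every $x$,
\begin{equation}\label{eqn:close}
  \|h(x)-f(x)\|\le DN^{1/p}\big(\sqrt p\,Lr+1\big).
\end{equation}

\section{The Main Result}
Theorem~\ref{thm:main} rests on two statements about subsets of $\ell_p^N$. The
first treats $p<2$, and allows a target with a different exponent $q$. The
second treats $p>2$.

\begin{theorem}\label{thm:below}
Let $1\le q\le p<2$ and $D\ge1$, and let $m\ge2$ and $N\ge1$ be integers with
\[
  N^{1-1/p}\sqrt{\min\{q',\,2+\log N\}}\ \le\ \frac{\sqrt m}{280D}.
\]
There is a set of at most $(121DN)^m$ points in $\ell_p^N$ that embeds with
distortion $D$ into a $d$-dimensional subspace of $L_q$ only if
\[
  d^{1/q-1/2}\ \ge\ \frac{N^{1/p-1/2}}{280D}.
\]
\end{theorem}

\begin{theorem}\label{thm:above}
Let $2<p<\infty$ and $D\ge1$, and let $m\ge2$ and $N\ge1$ be integers with
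\[
  N^{1/p}\sqrt p\ \le\ \frac{\sqrt m}{280D}.
\]
There is a set of at most $m^{C_pm}$ points in $\ell_p^N$ that embeds with
distortion $D$ into a $d$-dimensional subspace of $L_p$ only if $d\ge cN/D^3$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a small constant $b_p\in(0,1)$, set
\[
  m=\left\lfloor\frac{b_p\log n}{\log\log n}\right\rfloor
  \qquad\text{and}\qquad
  N=\left\lfloor\left(\frac{\sqrt m}{280D\sqrt{p^*}}\right)^{p^*}\right\rfloor .
\]
If $m<2$ or $N=0$, then the claimed bound is at most $1$ once $c_p$ is small
enough and $C_p\ge p^*$, so any two points will do.

Otherwise, apply Theorem~\ref{thm:below} with $q=p$ if $p<2$, and
Theorem~\ref{thm:above} if $p>2$. Since $D\le\sqrt m$ and $N\le m^{p^*/2}$, the
resulting set has at most $m^{C_pm}$ points. This is at most $n$ when $b_p$ is
small. The set requires dimension at least $N(280D)^{-2p/(2-p)}$ in the first
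case, and at least $cN/D^3$ in the second. Finally,
$N\ge c_pD^{-p^*}(\log n/\log\log n)^{p^*/2}$.
\end{proof}

The proofs of the two theorems take up the rest of this section. We first
explain where the exponent $p^*/2$ comes from, and why the two cases need
different arguments.

\subsection{Intuition for the Proof}
Consider the sum
\[
  \|Av\|_s^s=\sum_{i\le N}|\ip{a_i}{v}|^s
\]
for random unit vectors $a_i\in\R^m$. When $s=2$, it can be sparsified to $O(m)$
terms however large $N$ is~\cite{BSS}. When $s>2$ and $N$ is a small multiple of
$m^{s/2}$, no term can be dropped. At $v=a_i$ the $i$th term equals $1$, while
the others add up to only about $Nm^{-s/2}$. Thus $\R^m$ has room for about
$m^{s/2}$ indispensable directions, although a fine net of its ball has only
$m^{O(m)}$ points. We use this with $s=p^*$.

For $p>2$, a single matrix $A$ is not enough, because a net of its column space
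already lies in dimension $m$. So we take many independent matrices. Describing
one of them takes about $Nm$ parameters, and describing a linear map from $\R^m$
into a given $d$-dimensional space takes only $dm$. The target space has
parameters of its own, but they must be shared among all the matrices. Once
there are enough matrices, this forces $d$ to be of order $N$.

For $p<2$ we use the dual statement. We have $|\sum_iu_ia_i|=O(\|u\|_p)$ for all
$u$, and the two sides are comparable only when a few entries of $u$ carry much
of its norm. Rounding lets us apply this to an arbitrary embedding. As $x$
moves, $\sigma(x)$ changes by one coordinate vector at a time. So each
coordinate of the embedding is a step function of $x$, and its average gradient
has the form $\sum_iu_ia_i$, where $u_i$ measures its jumps across the
hyperplanes normal to $a_i$. To separate distant points efficiently, a
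coordinate must concentrate its jumps on a few indices $i$. But the Lipschitz
condition limits the total jump that any one index can carry. So the embedding
needs about as many coordinates as there are indices.

\subsection{Proof by Averaging Jumps}
Here we prove Theorem~\ref{thm:below}. The first lemma supplies the matrix.

\begin{lemma}[Random Directions]\label{lem:directions}
Let $m\ge2$ and $1\le q\le2$, and put $\kappa=2\,\E\|g\|_{q'}/\sqrt m$. There
are unit vectors $a_1,\dots,a_N\in\R^m$, no two parallel, such that
\[
  \Big|\sum_iu_ia_i\Big|\ \le\ 2|u|+2\kappa\|u\|_q
  \qquad\text{for all }u\in\R^N .
\]
\end{lemma}
\begin{proof}
Let $U=\{u:|u|\le1,\ \kappa\|u\|_q\le1\}$. Then
$\E\sup_U\ip gu\le\E\|g\|_{q'}/\kappa=\sqrt m/2$. By Lemma~\ref{lem:chevet},
random unit vectors satisfy $\sup_U|\sum_iu_ia_i|\le2$ with positive
probability, and almost surely no two of them are parallel. The lemma follows by
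scaling $u$.
\end{proof}

The second lemma shows that the derivative of the smoothed embedding is a sum of
$N$ rank-one maps, each of bounded norm. The functionals in this sum are the
$a_i$, whatever the embedding.

\begin{lemma}[Average Jumps]\label{lem:jumps}
Suppose that no two rows of $A$ are parallel, and define $h$ as in
Section~\ref{sec:rounding} with $r=1/L$. For every $x\in\R^m$ there are vectors
$z_1,\dots,z_N\in Z$ with $\|z_i\|\le2DL$ such that
\[
  \partial_vh(x)=\sum_i\ip{a_i}v\,z_i\qquad\text{for all }v\in\R^m .
\]
\end{lemma}
\begin{proof}
Let $\rho$ be the density of $G/L$, so that $h(x)=\int f(y)\rho(y-x)\,dy$. The
function $f$ takes a constant value $f_P$ on each open cell $P$ of the
hyperplanes $H_{ik}$. We differentiate under the integral and apply the
divergence theorem on each cell, which is valid because $\rho$ decays rapidly.
Writing $\nu_P$ for the outer unit normal, we get
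\[
  \partial_vh(x)=-\sum_Pf_P\int_P\ip{\nabla\rho(y-x)}v\,dy
  =-\sum_Pf_P\int_{\partial P}\rho(y-x)\ip{\nu_P}v\,dS(y).
\]
The hyperplanes are distinct. So a facet $\Phi\subset H_{ik}$ separates two
cells $\Phi^-$ and $\Phi^+$, with outer normals $a_i$ and $-a_i$, on which the
values of $\sigma$ differ only by $1$ in coordinate $i$. By
\eqref{eqn:distortion}, $\|f_{\Phi^+}-f_{\Phi^-}\|\le D$. Grouping the boundary
terms by facets gives the formula in the lemma, with
\[
  z_i=\sum_k\sum_{\Phi\subset H_{ik}}(f_{\Phi^+}-f_{\Phi^-})
      \int_\Phi\rho(y-x)\,dS(y).
\]
The facets in $H_{ik}$ tile it up to a null set. The integral of $\rho(y-x)$
over $H_{ik}$ is the density of $\ip{a_i}{x+G/L}$ at $k/L$. Therefore
\[
  \|z_i\|\le D\sum_{k\in\mathbb Z}L\,\varphi\big(k-L\ip{a_i}x\big)
  \le DL\,(1+\varphi(0))\le2DL,
\]
because the sum of a unimodal function over a translate of $\mathbb Z$ is at most
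its integral plus its maximum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Take $A$ from Lemma~\ref{lem:directions}, and let $L=30\lceil D\rceil$ and
$r=1/L$. By \eqref{eqn:count}, the set $X(A,L)$ has at most $(121DN)^m$ points.
Suppose that it embeds with distortion $D$ into a $d$-dimensional subspace $Z$
of $L_q$. We estimate the two sides of \eqref{eqn:pisier}.

We begin with the left side. Let $\gamma'$ be an independent copy of $\gamma$.
As $\psi(\gamma')$ has mean zero,
\[
  \E|\psi(\gamma)-\psi(\gamma')|\ge\E|\psi(\gamma)|
  =\int_0^1\Pr[|\gamma|>t]\,dt\ge\int_0^1(1-t)\,dt=\frac12 .
\]
So each entry of $\sigma(G)-\sigma(G')$ has expected absolute value at least
$L/2-1$, and
\[
  \E\|f(G)-f(G')\|\ \ge\ N^{1/p-1}\,\E\|\sigma(G)-\sigma(G')\|_1
  \ \ge\ N^{1/p}(L/2-1).
\]
By \eqref{eqn:close}, $\|h(x)-f(x)\|\le3DN^{1/p}$ for all $x$. Hence
\begin{equation}\label{eqn:left}
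  \E\|h(G)-h(G')\|\ \ge\ N^{1/p}(L/2-1-6D)\ \ge\ LN^{1/p}/4 .
\end{equation}

For the right side, fix $x$ and let $z_1,\dots,z_N$ be given by
Lemma~\ref{lem:jumps}. These are functions of a variable $\omega$. For each
$\omega$, the number $\sum_i\ip{a_i}{G'}z_i(\omega)$ is a centered Gaussian with
standard deviation $|\sum_iz_i(\omega)a_i|$. Since $q\le2$,
\begin{align*}
  \E\|\partial_{G'}h(x)\|_q
  &\le\Big(\int\Big|\sum_iz_i(\omega)a_i\Big|^q\,d\omega\Big)^{1/q}\\
  &\le2\Big\|\Big(\sum_iz_i^2\Big)^{1/2}\Big\|_q
      +2\kappa\Big(\sum_i\|z_i\|_q^q\Big)^{1/q}
  &&\text{by Lemma~\ref{lem:directions} at each $\omega$}\\
  &\le8DL\,d^{1/q-1/2}\sqrt N+4DL\,\kappa N^{1/q}
  &&\text{by Lemma~\ref{lem:square}.}
\end{align*}
Let $s=\min\{q',2+\log N\}$. By \eqref{eqn:width},
$\kappa N^{1/q}\le2eN\sqrt{s/m}$. The bound above holds for every $x$, so
\eqref{eqn:pisier} and \eqref{eqn:left} give
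\[
  \frac{LN^{1/p}}4\ \le\ 4\pi DL\Big(d^{1/q-1/2}\sqrt N+eN\sqrt{s/m}\Big).
\]
As $16\pi e<140$, this implies
\[
  \frac1{140D}\ \le\ \frac{d^{1/q-1/2}}{N^{1/p-1/2}}+N^{1-1/p}\sqrt{s/m}.
\]
By hypothesis the second term is at most $1/(280D)$. So the first is at least
$1/(280D)$.
\end{proof}

\subsection{Proof by Counting Matrices}
We now prove Theorem~\ref{thm:above}. Throughout this subsection $p>2$. The
following definition records what an embedding of $X(A,L)$ tells us about its
target.

\begin{definition}
A normed space $Z$ \emph{$D$-fits} the matrix $A$ if there is a linear map
$u:\R^m\to Z$ such that
\[
  \|uv\|\le D\Big(\|Av\|_p+\frac{|v|}{\sqrt m}\Big)\quad\text{for all }v,
  \qquad\text{and}\qquad
  \frac1N\sum_i\|ua_i\|\ge\frac15 .
\]
\end{definition}

The lower bound is required only on average over the rows. This is what allows
us to find $u$ while keeping $L$ polynomial in $m$.

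\begin{lemma}[Linearization]\label{lem:linear}
Let $L\ge4D\sqrt{pm}\,N^{2/p}$. If $X(A,L)$ embeds with distortion $D$ into a
finite-dimensional space $Z$, then $Z$ $D$-fits $A$.
\end{lemma}
\begin{proof}
Define $f$ and $h$ as in Section~\ref{sec:rounding}, with
$r=1/(4D\sqrt p\,N^{1/p})$. By \eqref{eqn:close}, $\|h(x)-f(x)\|\le L/2$ for all
$x$.

We first bound the derivative from above. For a unit vector $v$ we have
$\partial_vh(x)=r^{-1}\E[\ip Gvf(x+rG)]$. The reflection
$\widetilde G=G-2\ip Gvv$ has the same distribution as $G$, and
$\ip{\widetilde G}v=-\ip Gv$. So
\[
  \partial_vh(x)=\frac1{2r}\,
  \E\Big[\ip Gv\big(f(x+rG)-f(x+r\widetilde G)\big)\Big].
\]
By \eqref{eqn:coarse} and the choice of $L$,
\begin{align}
  \|\partial_vh(x)\|
  &\le\frac D{2r}\,\E\Big[|\gamma|\big(2Lr|\gamma|\,\|Av\|_p+N^{1/p}\big)\Big]
  \notag\\
  &\le DL\|Av\|_p+2D^2\sqrt p\,N^{2/p}
  \ \le\ DL\Big(\|Av\|_p+\frac1{\sqrt m}\Big).\label{eqn:upper}
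\end{align}

Next we bound it from below in direction $a_i$. If $y$ is orthogonal to $a_i$,
then the $i$th coordinates of $\sigma(y+a_i)$ and $\sigma(y-a_i)$ are $L$ and
$-L$. Hence $\|f(y+a_i)-f(y-a_i)\|\ge2L$, and
\[
  \int_{-1}^1\|\partial_{a_i}h(y+ta_i)\|\,dt
  \ \ge\ \|h(y+a_i)-h(y-a_i)\|\ \ge\ L .
\]
Since $\varphi\ge1/5$ on $[-1,1]$, averaging over a standard Gaussian vector $y$
in $a_i^\perp$ gives $\E\|\partial_{a_i}h(G)\|\ge L/5$. This holds for every
$i$, so there is a point $x$ with
$\frac1N\sum_i\|\partial_{a_i}h(x)\|\ge L/5$. In view of \eqref{eqn:upper}, the
map $uv=\partial_vh(x)/L$ has both of the required properties.
\end{proof}

Call $A$ \emph{tame} if $\|Av\|_p\le4|v|$ for all $v$. The next lemma says that
a fixed space of small dimension fits at most half of the tame matrices.

\begin{lemma}[Few Matrices Fit]\label{lem:fit}
There is an absolute constant $c_0\in(0,1)$ with the following property. Suppose
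that $m\ge2$, $N^{1/p}\sqrt p\le\sqrt m/(60D)$ and $1\le d\le c_0N/D^3$. Let $Z$
be a $d$-dimensional normed space, and let $A$ have independent uniformly random
unit rows. Then $A$ is tame with probability at least $1/2$, and
\[
  \Pr\big[\,Z\text{ $D$-fits }A\ \big|\ A\text{ is tame}\,\big]\le1/2 .
\]
\end{lemma}
\begin{proof}
The norm of $A$ from $\ell_2^m$ to $\ell_p^N$ is the supremum of
$|\sum_iw_ia_i|$ over $\|w\|_{p'}\le1$. Since $p'<2$, Lemma~\ref{lem:chevet} and
\eqref{eqn:width} bound its expectation by $1+2\sqrt p\,N^{1/p}/\sqrt m\le2$.
The first claim follows from Markov's inequality.

Let $\theta$ be a uniformly random unit vector in $\R^m$. For every matrix $A$
with unit rows,
\[
  \E_\theta\|A\theta\|_p=\frac{\E\|AG\|_p}{\E|G|}
  \le\frac{2\sqrt p\,N^{1/p}}{\sqrt m}.
\]
Suppose that $A$ is tame and that $u$ witnesses that $Z$ $D$-fits $A$. Then $u$
has operator norm at most $5D$, and
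$\E_\theta\|u\theta\|\le3D\sqrt p\,N^{1/p}/\sqrt m\le1/20$. So $u$ belongs to
\[
  \mathcal U=\Big\{u:\R^m\to Z\text{ linear}\ :\ \|u\|\le5D,\ \
  \E_\theta\|u\theta\|\le\tfrac1{20}\Big\},
\]
a set that does not depend on $A$.

Fix a maximal $\frac1{20}$-separated subset of $\mathcal U$ in the operator
norm. By the usual volume argument it has at most $(201D)^{md}$ elements. One of
them, $u_0$, is within $1/20$ of $u$, and therefore satisfies
\[
  \frac1N\sum_i\|u_0a_i\|\ \ge\ \frac3{20}\ \ge\ \E_\theta\|u_0\theta\|+\frac1{10}.
\]
For a fixed $u_0$, \eqref{eqn:concentration} bounds the probability of this
event by $\exp(-c_1Nm/D^2)$, where $c_1\in(0,1)$ is an absolute constant. Take
$c_0=c_1/7$. As $\log(201D)\le6D$, the probability that $A$ is tame and $Z$
$D$-fits it is at most
\[
  \exp\big(6mdD-c_1Nm/D^2\big)\le\exp(-mdD)\le e^{-2}<\frac14 .
\]
Dividing by the probability that $A$ is tame completes the proof.
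\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
Let $d=\lfloor c_0N/(4D)^3\rfloor$. It suffices to find a set that does not embed
with distortion $D$ into any subspace of $L_p$ of dimension at most $d$. If
$d=0$, we may take any two points. Otherwise, let $\mathcal Z$ be the family
given by Lemma~\ref{lem:few}, and put $Q=\lceil\log_2|\mathcal Z|\rceil+1$.

Draw $A_1,\dots,A_Q$ independently from the distribution of
Lemma~\ref{lem:fit}, conditioned on being tame. That lemma applies with $4D$ in
place of $D$. So each $Z\in\mathcal Z$ $4D$-fits all of $A_1,\dots,A_Q$ with
probability at most $2^{-Q}$. As $|\mathcal Z|\,2^{-Q}<1$, we can fix the
matrices so that no member of $\mathcal Z$ $4D$-fits them all. Let
\[
  L=\big\lceil16D\sqrt{pm}\,N^{2/p}\big\rceil
  \qquad\text{and}\qquad
  X=\bigcup_{j\le Q}X(A_j,L)\ \subset\ \ell_p^N .
\]

If $X$ embedded with distortion $D$ into a subspace of $L_p$ of dimension at
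most $d$, then it would embed with distortion $4D$ into some $Z\in\mathcal Z$.
By Lemma~\ref{lem:linear}, this $Z$ would $4D$-fit every $A_j$, which is a
contradiction.

It remains to count the points. We have $D\le\sqrt m$ and
$d\le N\le m^{p/2}$, so $L$ and $Q$ are at most $m^{C_p}$. By
\eqref{eqn:count}, $|X|\le Q\,(2LN+1)^m\le m^{C_pm}$.
\end{proof}

\section{Embeddings into $\ell_1$}\label{sec:ellone}
The upper bound in Theorem~\ref{thm:ellone} holds for every target exponent
$q<p$. The proof starts from the classical projection by $p$-stable random
variables. This projection has the right $q$th moments, but its tails are too
heavy for a small sample to preserve all distances. We truncate its increments
along the edges of a random tree, where they can be summed back into a function.
The plan of truncating increments and then restoring consistency also underlies
the approach of~\cite{OpenAI}, which uses electrical flows for the second step.

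\begin{proposition}\label{pro:upper}
Let $1\le q<p<2$ and $D>1$. Every $n$-point subset of $L_p$ embeds with
distortion $D$ into $\ell_q^d$ for some
\[
  d\ \le\ C_{p,q,D}\,(\log n)^{1+pq/(p-q)} .
\]
\end{proposition}
\begin{proof}
By~\cite{Ball} we may assume that the set $X$ lies in some $\ell_p^M$. Let
$\xi,\xi_1,\dots,\xi_M$ be independent symmetric $p$-stable variables, scaled so
that $\E|\xi|^q=1$, and put $Y(x)=\sum_i\xi_ix_i$. Then $Y(y)-Y(x)$ has the
distribution of $\|x-y\|_p\,\xi$. Since $\Pr[|\xi|>t]\le C_{p,q}t^{-p}$, for every
$K>0$ we have
\[
  \big(\E(|\xi|-K)_+^q\big)^{1/q}\le C_{p,q}K^{1-p/q}.
\]

The theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT}, combined with Gupta's
removal of Steiner points~\cite{Gupta}, gives a random tree $T$ with vertex set
$X$ and the following property. If each edge $\{v,w\}$ has length $\|v-w\|_p$,
then for all $x,y\in X$ the expected length of the path from $x$ to $y$ is at
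most $\Lambda\|x-y\|_p$, where $\Lambda=C\log n$. We take $T$ independent of $Y$.

Fix $0<\epsilon\le1/2$, and choose $K=(C_{p,q}\Lambda/\epsilon)^{q/(p-q)}$. For
$v,w\in X$, let $\Delta(v,w)$ be $Y(w)-Y(v)$ truncated to the interval with
endpoints $\pm K\|v-w\|_p$. Fix a root in $X$, and let $F_T(x)$ be the sum of
$\Delta$ over the path in $T$ from the root to $x$. As $\Delta$ is antisymmetric,
$F_T(y)-F_T(x)$ is the sum of $\Delta$ over the path from $x$ to $y$. Define
$F=\E_TF_T$, which is a random function depending only on $Y$. It always
satisfies
\[
  |F(y)-F(x)|\le K\Lambda\|x-y\|_p .
\]

The difference between $Y(y)-Y(x)$ and $F_T(y)-F_T(x)$ is the sum of the
truncation errors along the path. By Minkowski's inequality,
\[
  \Big(\E_Y\big|(Y(y)-Y(x))-(F(y)-F(x))\big|^q\Big)^{1/q}
  \le C_{p,q}K^{1-p/q}\Lambda\|x-y\|_p=\epsilon\|x-y\|_p .
\]
So for $x\ne y$, the variable $|F(y)-F(x)|^q/\|x-y\|_p^q$ is at most
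$(K\Lambda)^q$, and its mean lies between $(1-\epsilon)^q$ and $(1+\epsilon)^q$.

Now use $d=\lceil C\epsilon^{-2}(K\Lambda)^q\log n\rceil$ independent copies of
$F$ as coordinates. By the Chernoff bound and a union bound over pairs, with
positive probability all the empirical means are within a factor $1\pm\epsilon$
of their expectations. After scaling, we get an embedding with distortion at
most $(1+\epsilon)^2/(1-\epsilon)^2$, which is at most $D$ for small $\epsilon$.
The exponent of $\log n$ in $d$ is $1+q\,(1+q/(p-q))=1+pq/(p-q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ellone}]
The upper bound is Proposition~\ref{pro:upper} with $q=1$. For the lower bound
we may assume that $n$ is large. For a small constant $b=b(p,D)>0$, set
\[
  m=\left\lfloor\frac{b\log n}{\log\log n}\right\rfloor
  \qquad\text{and}\qquad
  N=\left\lfloor\left(\frac{bm}{\log m}\right)^{p'/2}\right\rfloor .
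\]
Then $N^{1-1/p}\sqrt{2+\log N}\le\sqrt m/(280D)$ and $(121DN)^m\le n$. As
$\ell_1^d$ is a subspace of $L_1$, Theorem~\ref{thm:below} with $q=1$ gives
$d(n)\ge N^{2/p-1}/(280D)^2$. It remains to note that
$(p'/2)(2/p-1)=p'/2-1$.
\end{proof}

\section{Conclusion}
Theorem~\ref{thm:main} settles which $L_p$ spaces have logarithmic dimension
reduction. It does not determine how the dimension grows in the others. For
fixed $p\ne2$ in $(1,\infty)$ and fixed $D>1$, the answer lies between
$(\log n)^{p^*/2-o(1)}$ and the bound $n^{o(1)}$ of~\cite{OpenAI}.

A sharper analysis of our examples cannot narrow this gap, because they already
lie in $\ell_p^N$. Nor can we simply increase $N$: once $N$ is much larger than
$m^{p^*/2}$, the norm of $A$ from $\ell_2^m$ to $\ell_{p^*}^N$ is unbounded, and
both arguments break down. In the other direction, Proposition~\ref{pro:upper}
gives polylogarithmic dimension for all $q<p<2$, but its exponent tends to
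infinity as $q\to p$. We expect that a polylogarithmic bound still holds when
$q=p$.

\begin{conjecture}
For every $1<p<\infty$ there are constants $D$ and $C$ such that every $n$-point
subset of $L_p$ embeds with distortion $D$ into $\ell_p^d$ for some
$d\le C(\log n)^C$.
\end{conjecture}

If this is true, then Theorem~\ref{thm:main} shows that the exponent is at least
$p^*/2$. In particular, it must grow without bound as $p$ approaches either $1$
or $\infty$.

\end{document}
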